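# The fractional Edwards measure: existence up to the Flory exponent, singularity, and blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fractional Brownian motion in $\mathbb R^d$, $d\ge2$, has double points exactly when $dH<2$. In this whole range, and for every positive coupling constant, we prove that the regularized Edwards polymer measures converge if and only if $H<3/(d+2)$. The limit is equivalent to the law of fractional Brownian motion if $dH<3/2$. It is singular and non-Gaussian if $dH\ge3/2$. For $H\neq1/2$, the measure had been constructed only for $dH<1$, and for $dH=1$ at small coupling.

## 1. Introduction

Let $X$ be fractional Brownian motion (fBm) in $\mathbb R^d$, $d\geq2$, with Hurst index $H$ and law $P$ on $C([0,1];\mathbb R^d)$. Write $X_{st}=X_t-X_s$ and $p_\varepsilon(x)=(2\pi\varepsilon)^{-d/2}e^{-|x|^2/2\varepsilon}$. For $g\ge0$ put
$$L_\varepsilon=\iint_{0<s<t<1}p_\varepsilon(X_{st})\,ds\,dt,\qquad \nu_{g,\varepsilon}=\frac{e^{-gL_\varepsilon}}{Ee^{-gL_\varepsilon}}\,P .$$

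Grothaus and Jahnert [GJ] construct time integrals of Donsker's delta for generalized grey Brownian motion, a scale mixture of fBm. They name intersection local times among the applications of such calculi; see also [SSB]. In Edwards' model of a polymer [E], the self-intersection local time has to be exponentiated, and its existence as a generalized function does not allow this. The basic question is whether $\nu_{g,\varepsilon}$ converges as $\varepsilon\to0$. The natural range is $dH<2$, where fBm has double points [T, BOS].

### Previous results

* For $H=1/2$, the limit was constructed by Varadhan [V] for $d=2$, and by Westwater [W] and Bolthausen [Bol] for $d=3$. Westwater also proved singularity for $d=3$.
* For general $H$, Grothaus, Oliveira, da Silva and Streit [GOSS] constructed it for $dH<1$, and for $dH=1$ with $g$ small. Later accounts [BFS, AKLN] record the same range. I know of no construction with $H\ne1/2$ and $dH>1$.
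* Hu and Nualart [HN, Theorem 1] proved that $L_\varepsilon-EL_\varepsilon$ converges in $L^2(P)$, to a limit $\bar L$, if and only if $dH<3/2$. This does not give integrability of $e^{-g\bar L}$.

### New results

**Theorem 1 (existence).** Let $dH<2$, $H<3/(d+2)$ and $g\ge0$. Then $\nu_{g,\varepsilon}$ converges weakly to a probability measure $\nu_g$. Moreover:

1. The finite-dimensional marginals converge in total variation. The limiting marginals have densities in every $L^q$, $q<\infty$, with respect to those of $P$.
2. $\nu_g(|X_{st}|^k)\le C_k|t-s|^{kH}$ for all $k\geq 1$.
3. The limit is the same if $L_\varepsilon$ is replaced by $\iint_{t-s>\delta_n}\rho_n(X_{st})\,ds\,dt$, where $0\le\delta_n\to0$ and the $\rho_n$ are bounded even probability densities converging weakly to the Dirac mass at $0$.

**Theorem 2 (equivalence and singularity).** Assume $dH<2$ and $H<3/(d+2)$.

(a) If $dH<3/2$, then $Ee^{-g\bar L}<\infty$ for every $g\ge0$, and $\nu_g=e^{-g\bar L}P/Ee^{-g\bar L}$.

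(b) If $dH\ge3/2$, the measures $\nu_g$, $g\ge0$, are mutually singular, and $\nu_g$ is not Gaussian for $g>0$.

**Theorem 3 (blow-up).** Let $H\ge3/(d+2)$, $H>1/2$ and $g>0$. Then $\nu_{g,\varepsilon}(\|X\|_\infty\le R)\to0$ for every $R$.

If $dH<2$ and $H\ge3/(d+2)$, then $d\le3$, so $H>1/2$. The theorems therefore settle the whole range $dH<2$:

| | equivalent to $P$ | singular | no limit |
|---|---|---|---|
| $d=2$ | $H<3/4$ | never | $3/4\le H<1$ |
| $d=3$ | $H<1/2$ | $1/2\le H<3/5$ | $3/5\le H<2/3$ |
| $d\ge4$ | $H<3/(2d)$ | $3/(2d)\le H<2/d$ | never |

The threshold $3/(d+2)$ equals Flory's exponent. We make no claim about the long-time behaviour of the polymer.

The results transfer to generalized grey Brownian motion. This process has the law of $\sqrt\Theta\,X$, where $\Theta>0$ is independent of $X$ and has a Mittag-Leffler function as Laplace transform [GJ].

**Corollary 4.** Let $dH<2$ and $g>0$. Weight $\sqrt\Theta X$ by $e^{-gL_\varepsilon(\sqrt\Theta X)}$, normalized conditionally on $\Theta$. The resulting laws converge weakly if and only if $H<3/(d+2)$.

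Indeed $L_\varepsilon(\sqrt\theta X)=\theta^{-d/2}L_{\varepsilon/\theta}(X)$, so this follows from Theorems 1 and 3 by dominated convergence.

### Method

The interaction between two adjacent intervals of length $r$ has size $r^{2-dH}$, and there are $1/r$ such pairs. We show that the influence of one pair on a macroscopic observable is damped by $r^\alpha$, for any $\alpha<\min(1,2-2H)$. The sum over scales then converges under the hypotheses of Theorem 1. Neither the Markov property nor explicit counterterms are needed.

Several ingredients are borrowed. Splitting the interaction between subintervals goes back to [V, W]. Discarding interactions by positivity and differentiating in the cutoff are used in [BFF, Bol]. Our representation of fBm is of the micropulse type of [CM]. Finite-range decompositions, hypercontractivity and decoupling inequalities are standard tools of constructive field theory.

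## 2. Gaussian preliminaries

Norms $\|\cdot\|_q$ refer to the underlying Gaussian measure. Intervals are called *disjoint* if their interiors are. Put $D_I(t)=\operatorname{dist}(t,I^c)$.

On the set of open intervals $Q=(y,y+r)$, let $\mu(dQ)=c_Hr^{2H-4}\,dy\,dr$. Let $W$ be an $\mathbb R^d$-valued white noise with intensity $\mu$, and set
$$X_t=\int\big(D_Q(t)-D_Q(0)\big)\,W(dQ),\qquad t\in\mathbb R.$$
Since $\int(D_Q(t)-D_Q(s))^2dy\le C\min(r^3,r|t-s|^2)$, the variance is finite. By translation invariance and scaling, $X$ is fBm for a suitable $c_H$. We work on the probability space of $W$. A random variable is *even* if it is invariant under $W\mapsto-W$.

For a compact interval $I$, the *inner noise* is the restriction of $W$ to $\{Q\subset I\}$. Let $\mathcal G_I$ be generated by the rest of the noise, and let $E_I=E[\,\cdot\mid\mathcal G_I]$. Let $\mathcal A_I$ be generated by the inner noise and the $X_{st}$ with $s,t\in I$. We call $\mathcal A_I$-measurable variables *$I$-local*. Put $Y^I_t=\int_{Q\subset I}D_Q(t)\,W(dQ)$. We use the following facts throughout.

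* $\mathcal A_I$ increases with $I$, and $\mathcal G_I$ decreases. If $I,I'$ are disjoint, then $\mathcal A_{I'}\subset\mathcal G_I$. The increment $X_{st}$ is $\mathcal G_I$-measurable unless $s$ or $t$ is interior to $I$.
* $E_I$ preserves $I$-locality, and $E[\,\cdot\mid\mathcal A_I]$ preserves $\mathcal G_I$-measurability. This is because $\mathcal A_I$ is generated by the inner noise and the $\mathcal G_I$-measurable increments of $X-Y^I$ on $I$.
* The $E_I$ commute. If the $I_i$ are disjoint and $U_i$ is $I_i$-local, then $E_{I_1}\cdots E_{I_k}\prod U_i=\prod E_{I_i}U_i$.
* By scaling, each coordinate of $Y^I_t$ has variance at least $cD_I(t)^{2H}$.

Let $\mathcal H_I\subset L^2(\mu)$ be the closed subspace generating $\mathcal A_I$. Its elements vanish on the intervals $Q$ that do not meet $I$.

**Lemma 5.** For $h\in\mathcal H_I$ and $\Lambda>0$,
$$\int_{|Q|\ge\Lambda}h^2\,d\mu\le C(|I|/\Lambda)^{2-2H}\|h\|^2.$$

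*Proof.* We may assume $\Lambda\ge2|I|$. By density we may also assume that $h(Q)=\langle f,D_Q\rangle$ for $|Q|\ge2|I|$, where $f$ is a finitely supported signed measure on $I$ of total mass zero.

Fix $r\ge2|I|$. At most one of the three kinks of $D_Q$ is interior to $I$. Hence
$$\int h^2\,dy=n(f)+(r-2|I|)\langle f,t\rangle^2,$$
where
$$n(f)=\int_I\Big(\langle f,(t-c)_+\rangle^2+\langle f,(c-t)_+\rangle^2+\langle f,|t-c|\rangle^2\Big)dc .$$
As $t-c=(t-c)_+-(c-t)_+$, we have $|I|\langle f,t\rangle^2\le2n(f)$. Thus $n(f)\le\int h^2dy\le2rn(f)/|I|$. Integrate against $r^{2H-4}dr$, using the upper bound on $r\ge\Lambda$ and the lower bound on $r\ge2|I|$. ∎

**Lemma 6 (contraction).** Let $I\subset K$ and $q\ge2$, and let $U$ be even and centred. Suppose either that $U$ is $I$-local and $\tilde U=E_KU$, or that $U$ is $\mathcal G_K$-measurable and $\tilde U=E[U|\mathcal A_I]$. Then
$$\|\tilde U\|_q\le Cq\Big(1+\frac{\operatorname{dist}(I,K^c)}{|I|}\Big)^{2H-2}\|U\|_q .$$

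*Proof.* We have $\tilde U=\Gamma(S)U$, where $\Gamma$ is second quantization and $S$ is a product of the projections onto $\mathcal H_I$ and $L^2(\{Q\not\subset K\})$. Lemma 5 gives $\|S\|^2\le C(1+\operatorname{dist}(I,K^c)/|I|)^{2H-2}$.

If $(q-1)\|S\|^2\ge1$, use $\|\tilde U\|_q\le\|U\|_q$. Otherwise Nelson's hypercontractivity theorem [N] gives
$$\|\Gamma(S)U\|_q\le\|\Gamma(\sqrt{q-1}\,S)U\|_2\le(q-1)\|S\|^2\|U\|_2,$$
because $U$ has no chaos components of order $0$ or $1$. ∎

**Lemma 7 (decoupling).** Let $(2H-1)_+<\gamma_0<1$. There is $C_0$ such that, if $I_1,\dots,I_N$ are disjoint intervals of equal length and $U_i$ is $I_i$-local, then for $q\ge1$
$$\Big\|\prod U_i\Big\|_q\le\prod\|U_i\|_{C_0N^{\gamma_0}q}.$$

*Proof.* Let $r$ be the common length. An interval $Q$ meets at most
$$\min(N,2+|Q|/r)\le N^{\gamma_0}(2+|Q|/r)^{1-\gamma_0}$$
of the $I_i$. Since $1-\gamma_0<2-2H$, Cauchy–Schwarz and Lemma 5 give
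$$\Big\|\sum h_i\Big\|^2\le C_0N^{\gamma_0}\sum\|h_i\|^2\qquad(h_i\in\mathcal H_{I_i}).$$
Now use [CDP, Theorem 1(i)]: if the joint covariance of centred Gaussian vectors $\xi_i$ is at most $\lambda$ times its block diagonal, then $E\prod|f_i(\xi_i)|\le\prod\|f_i(\xi_i)\|_\lambda$. This extends to infinite dimensions by martingale convergence and Fatou's lemma. ∎

The next fact is standard. We include its short proof.

**Lemma 8.** Let $dH<2$, let $I,I'$ be disjoint of length at most $r$, and let $A\subset I\times I'$ be Borel. For a bounded probability density $\rho$ put $J_\rho=\iint_A\rho(X_{st})\,ds\,dt$. Then $\|J_\rho\|_2\le Cr^{2-dH}$, and $J_\rho$ converges in $L^2$ as $\rho$ tends weakly to the Dirac mass at $0$.

*Proof.* In each coordinate, the covariance matrix of $(X_{st},X_{s't'})$ dominates those of $(Y^I_s,Y^I_{s'})$ and $(Y^{I'}_t,Y^{I'}_{t'})$. The first of these has determinant at least $c[D_I(s)\min(D_I(s'),|s-s'|)]^{2H}$, and similarly for the second. Taking the geometric mean, the joint density of $(X_{st},X_{s't'})$ is continuous and bounded by
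$$C\big[D_I(s)\min(D_I(s'),|s-s'|)\,D_{I'}(t)\min(D_{I'}(t'),|t-t'|)\big]^{-dH/2}.$$
This has integral at most $Cr^{4-2dH}$. By dominated convergence, $EJ_\rho J_{\rho'}$ has a limit as $\rho$ and $\rho'$ tend to the Dirac mass. ∎

## 3. Bounds uniform in the regularization

In Sections 3 and 4, fix $g_0<\infty$ and exponents
$$1<a<\min(2,3-2H),\qquad\kappa=2-a,\qquad(2H-1)_+<\gamma_0<\gamma<\beta<\kappa .$$

A Borel kernel $v(s,t,x)\ge0$ is *admissible* if it is bounded, is even in $x$, vanishes unless $0\le s<t\le1$, and satisfies
$$\sup_y\int v(s,t,y+x)\,p_{\sigma^{2H}}(x)\,dx\le g_0\sigma^{-a}\qquad(0<\sigma\le t-s).\tag{3.1}$$
If $a\ge dH$ and $g\le g_0$, then $g\rho(x)$ defines an admissible kernel for every bounded even probability density $\rho$. Multiplying by a function of $(s,t)$ with values in $[0,1]$ preserves admissibility. **Constants do not depend on $v$, unless marked by a subscript $v$.**

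Write $v_{st}=v_{ts}=v(s,t,X_{st})$ for $s<t$. By (3.1), integrating out a Gaussian component of $X_{st}$ of variance at least $c\sigma^{2H}$, with $\sigma\le|t-s|$, bounds $v_{st}$ by $C\sigma^{-a}$. In particular, if $t$ is interior to $I$ and $s$ is not, then
$$E_Iv_{st}\le CD_I(t)^{-a}.\tag{3.2}$$

For disjoint sets $A,B\subset\mathbb R$ and an interval $I$, define
$$L(A)=\iint_{s<t;\ s,t\in A}v_{st},\qquad J(A,B)=\int_A\int_Bv_{st},$$
$$Z_I=Ee^{-L(I)},\qquad M_I=e^{-L(I)}/Z_I,\qquad F_I=E_IM_I,\qquad f_I=F_I-1 .$$
Let $\nu_I$ be the probability measure with density $M_I$. Put $Z=Z_{[0,1]}$ and $\nu=\nu_{[0,1]}$. The variable $f_I$ is $I$-local, even and centred.

If $s$ cuts $I$ into $I^-$ and $I^+$, positivity of $v$ gives $M_I\le zM_{I^-}M_{I^+}$ with $z=Z_{I^-}Z_{I^+}/Z_I$. We call this *cutting at $s$*. Put $\Phi_{I,s}=zF_{I^-}F_{I^+}$.

**Lemma 9.** If $I,I'$ are disjoint, $s\in I$ and $t\in I'$, then
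$$E_IE_{I'}[M_IM_{I'}v_{st}]\le C\big(D_I(s)D_{I'}(t)\big)^{-a/2}\,(E_I\Phi_{I,s}^2)^{1/2}(E_{I'}\Phi_{I',t}^2)^{1/2}.$$

*Proof.* Cut at $s$ and $t$. Integrate out the inner noise of the four pieces, on which $v_{st}$ does not depend. This bounds the left side by $E_IE_{I'}[\Phi_{I,s}\Phi_{I',t}v_{st}]$. Apply Cauchy–Schwarz with weight $v_{st}$. By (3.2), $E_{I'}[\Phi_{I,s}^2v_{st}]\le C\Phi_{I,s}^2D_{I'}(t)^{-a}$, and symmetrically for the other factor. ∎

**Proposition 10.** There are $\eta,r_0>0$ such that every interval $I$ of length $r\le r_0$ satisfies

(a) $\|f_I\|_{r^{-\eta}}\le r^\beta$;

(b) $E\big[F_I^{\,r^{-\gamma}}\big]\le2$;

(c) $Z_{I^-}Z_{I^+}\le2Z_I$ for every cut of $I$.

*Proof.* Put $\beta_1=\min(2\beta,\kappa)>\beta$. Choose an integer $N$ so large that
$$2C_0N^{\gamma_0}\le N^\gamma,\qquad\eta:=\frac{\log4}{\log N}<\min(\gamma,\beta_1-\beta).$$
Constants in this proof may depend on $N$ but not on $r_0$, which is chosen small at the end.

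Since $v$ is bounded, $M_I=1+O_v(r^2)$ uniformly. So (a)–(c) hold below some length depending on $v$. It therefore suffices to prove them for length $r\le r_0$, assuming them for all lengths at most $r/N$.

*Step 1: gluing.* Suppose (a)–(c) hold up to length $\varrho\le r_0$. Let $I_1,\dots,I_k$ be disjoint of length at most $\varrho$, with $k\le N+1$. Write $M_i=M_{I_i}$ and so on, and $E^*=\prod E_{I_i}$. We claim that
$$\frac{E^*e^{-L(\bigcup I_i)}}{\prod Z_i}=1+\sum f_i+R,\qquad\|R\|_{\varrho^{-\eta}/4}\le C\varrho^{\beta_1}.\tag{3.3}$$
With $J=\sum_{i<j}J(I_i,I_j)$, we have exactly
$$R=\sum_{i<j}f_if_j\prod_{l>j}F_l-E^*\Big[(1-e^{-J})\prod M_i\Big].$$
By (b) and $\eta<\gamma$, a product of at most $N+3$ factors $F$, for intervals of length at most $\varrho$, has bounded $L^{\varrho^{-\eta}}$ norm. By (a) and Hölder's inequality, the first sum is $O(\varrho^{2\beta})$ in the required norm. For the second term use $1-e^{-J}\le J$, Lemma 9 and (c). As $a<2$, the time integrals converge and give $O(\varrho^\kappa)$. This proves (3.3).

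*Step 2: proof of (c).* Take $\varrho=r/N$, so that $\varrho^{-\eta}/4=r^{-\eta}$. If the $I_i$ partition an interval $I'$, taking expectations in (3.3) gives
$$Z_{I'}\Big/\prod Z_i=1+O(r^{\beta_1}).\tag{3.4}$$
Divide $I$ into $N$ equal parts and add the cut point. Applying (3.4) to $I$, $I^-$ and $I^+$ proves (c).

*Step 3: proof of (a).* From now on $I_1,\dots,I_N$ are the $N$ equal parts of $I$. By (3.3) and (3.4),
$$s_I:=f_I-E_I\sum f_i\qquad\text{satisfies}\qquad\|s_I\|_{r^{-\eta}}\le Cr^{\beta_1}.$$
It is $I$-local, even and centred. The same holds for all shorter intervals.

Let $\mathcal D_k$ be the partition of $I$ into $N^k$ equal parts. Iterating the definition of $s_I$ gives
$$f_I=\sum_{k\ge0}\sum_{I'\in\mathcal D_k}E_Is_{I'},$$
since the remainder after $k$ steps is $O_v(N^{-k})$. Lemma 6 yields
$$\|f_I\|_{r^{-\eta}}\le Cr^{-\eta}\sum_{k\ge0}(rN^{-k})^{\beta_1}\sum_{j=1}^{N^k}j^{2H-2}\le Cr^{\beta_1-\eta}\sum_{k\ge0}N^{k(\gamma_0-\beta_1)}.$$
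This is at most $r^\beta$ if $r_0$ is small.

*Step 4: proof of (b).* Put $q=r^{-\gamma}$. By positivity and (3.4), $F_I\le(1+Cr^{\beta_1})E_I\prod F_i$. We have $2qC_0N^{\gamma_0}\le(r/N)^{-\gamma}$ and $\gamma<\beta_1$. So Lemma 7 and (b) for the $I_i$ give $EF_I^{2q}\le2^{N+1}$. By Cauchy–Schwarz, Chebyshev's inequality and (a),
$$EF_I^q\le\Big(1+\frac1{2q}\Big)^q+(EF_I^{2q})^{1/2}\,P\Big(f_I>\frac1{2q}\Big)^{1/2}\le e^{1/2}+Cr^{\beta-\gamma}\le2 .\qquad∎$$

We record a consequence. Let $K'\subset K$ and $|K|\le r_0$, and let $S^\pm$ be the components of $K\setminus K'$. Applying (3.3) to $(S^-,S^+)$ and to $(S^-,K',S^+)$ gives
$$E_{S^-}E_{S^+}\Big[\frac{Z_{K'}}{Z_K}e^{-L(K\setminus K')}\Big]=1+\omega,\qquad\|\omega\|_{|K|^{-\eta}/4}\le C|K|^\beta.\tag{3.5}$$

**Corollary 11.** For all $I\subset[-1,2]$ and $q<\infty$ we have $\|F_I\|_q\le C_q$. Also $Z_{I^-}Z_{I^+}\le CZ_I$ for every cut.

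*Proof.* Fix $q\ge2$. Partition $I$ by a grid of small fixed mesh $\varrho$, together with the cut point. There are $n\le3/\varrho+4$ pieces $I_i$, and all but at most four have length $\varrho$. Choose $\varrho\le r_0$ so that $5qC_0(3/\varrho)^{\gamma_0}\le\varrho^{-\gamma}$. By Lemma 7, Hölder's inequality and (b), every product of distinct $F_i$ has $L^q$ norm at most $2^n$.

By (a), $P(F_i<1/2)\le(2\varrho^\beta)^{\varrho^{-\eta}}$, which is at most $1/(2n)$ for small $\varrho$. Hence $E\prod M_i=E\prod F_i$ lies between $2^{-n-1}$ and $2^n$. With $J$ as in Step 1, Lemma 9 gives $E[J\prod M_i]\le C$. By Jensen's inequality,
$$Z_I\Big/\prod Z_i=E\Big[e^{-J}\prod M_i\Big]$$
is bounded below by a positive constant. It is also bounded above. The same holds for $I^\pm$, which gives the second claim. The first follows from $F_I\le CE_I\prod F_i$. ∎

Thus any bounded number of cuts costs only a constant factor.

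## 4. Decay of correlations across scales

Fix $0<\alpha<\min(1,2-2H)$. Choose $m_*\ge2$ so large that $\zeta=a/m_*$ satisfies $\max(\alpha,\kappa)<1-\zeta$.

The next lemma estimates one interaction leaving an interval whose core carries an arbitrary weight.

**Lemma 12.** Let $K=[x-\ell,x+\ell]$ with $|K|\le r_0$. Let $K'=[x-\ell/8,x+\ell/8]$, and let $S^\pm$ be the components of $K\setminus K'$. Suppose that
$$\frac1q+\frac1m+\frac1n=1,\qquad m,n\ge m_*,\qquad n\le|K|^{-\eta}/4 .$$
Let $b\ge0$ be $K'$-local. For each $t\notin K$ let $\Theta_t\ge0$ be $\mathcal G_K$-measurable with $\|\Theta_t\|_m\le1$. Then, for $\Lambda\ge\ell$,
$$\int_Kds\int_{|t-x|>\Lambda}dt\;E[\,bM_{S^-}M_{S^+}\Theta_tv_{st}]\le C\Lambda^\kappa(\ell/\Lambda)^{1-\zeta}\,\|E_{K'}b\|_q .$$

*Proof.* Fix $s$ and $t$. Cut $S^\pm$ at $s$ if it contains $s$, and integrate out the inner noise of the two or three pieces. This replaces $M_{S^-}M_{S^+}$ by a $K$-local, $\mathcal G_{K'}$-measurable variable $\Phi$ with $\|\Phi\|_n\le C$.

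Write $b=\bar b\,b_0$, where $\bar b=E_{K'}b$, and $b_0\geq0$ is $K'$-local with $E_{K'}b_0=1$. We claim that
$$\begin{aligned}E[b_0\bar b^{\,q}v_{st}]&\le C|t-s|^{-a}E\bar b^{\,q},\\ E[b_0\Phi^nv_{st}]&\le C\operatorname{dist}(t,K)^{-a}E\Phi^n,\\ E[b_0\Theta_t^mv_{st}]&\le CD_K(s)^{-a}E\Theta_t^m .\end{aligned}$$
In each case we integrate out a part of the noise on which only $v_{st}$ depends, and then use $E_{K'}b_0=1$.

For the first bound, apply (3.2) to the interval centred at $t$ of radius $|t-s|/3$. It is disjoint from $K'$. For the second, use the radius $\operatorname{dist}(t,K)$. For the third, when $|s-x|\ge\ell/4$, use the interval centred at $s$ of radius $D_K(s)/8$.

It remains to treat the third bound when $s\in K''=[x-\ell/4,x+\ell/4]$. Let $h$ be the indicator of the set of $Q\subset K$ that contain $K''$ in their left half or in their right half. This set has finite positive measure. The function $u\mapsto\int h(Q)D_Q(u)\,d\mu$ vanishes outside $K$. On $K''$ it is affine and symmetric about $x$, so it is a positive constant there. Hence $\int h\,dW$ is independent of $\mathcal A_{K'}\vee\mathcal G_K$. By scaling, it contributes variance $c\ell^{2H}$ to $X_{st}$. The claim follows.

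Now apply Hölder's inequality with weight $b_0v_{st}$. Since $D_K(s)$ and $\operatorname{dist}(t,K)$ are at most $|t-s|$, the integrand in the lemma is at most
$$C\|\bar b\|_q\,|t-s|^{-a}\Big(\frac{|t-s|^2}{D_K(s)\operatorname{dist}(t,K)}\Big)^\zeta .$$
The integral of this kernel over $s\in K$, $\ell<|t-x|<2\ell$, is finite because $a<2$ and $\zeta<1$. By scaling it equals $C\ell^\kappa$. For $|t-x|\ge2\ell$, its integral in $s$ is at most $C\ell^{1-\zeta}|t-x|^{\zeta-a}$. As $\zeta-a<-1$, integrating in $t$ finishes the proof. ∎

**Proposition 13.** There is $r_1>0$ with the following property. Let $0\le s<t\le1$, $r=t-s$ and $x=(s+t)/2$. Let $\varphi=\varphi(X_{st})$, where the function $\varphi\ge0$ is bounded and satisfies (3.1) in place of $v(s,t,\cdot)$.

(i) Let $\Psi$ be an even function, bounded by $1$, of the increments between points $t_0,\dots,t_k\in[0,1]$. With $\Delta=\min_i|x-t_i|$,
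$$|\operatorname{Cov}_\nu(\Psi,\varphi)|\le Cr^{-a}(r/\Delta)^\alpha .$$

(ii) If $\beta<\alpha$, $8r\le\ell\le r_1$ and $K=[x-\ell,x+\ell]$, then
$$|\nu(\varphi)-\nu_K(\varphi)|\le Cr^{-a}\ell^\beta(r/\ell)^\alpha .$$

*Proof.* **Step 1: set-up.** Let $\ell_0\le r_1$, $\ell_j=8^{-j}\ell_0$ and $K_j=[x-\ell_j,x+\ell_j]$. Let $S_j=K_j\setminus K_{j+1}$, with components $S_j^\pm$. Define exponents by
$$\frac1{m_j}=\frac1{m_*}-\ell_j^{\eta/2},\qquad\frac1{q_j}=1-\frac1{m_j},\qquad\frac1{n_j}=\frac1{m_{j+1}}-\frac1{m_j}.$$
For small $r_1$ we have $m_*\le m_j\le2m_*\le n_j\le|K_j|^{-\eta}/4$. Constants in Steps 1–4 do not depend on $r_1$.

Let $\Psi$ be any even $\mathcal G_{K_0}$-measurable variable with $|\Psi|\le1$. For bounded $K_j$-local $U$ and Borel $A\subset K_j$, put
$$\begin{aligned}T_j(U,A)={}&E\Big[U\,\Psi\,\frac{Z_{K_j}}Z\,e^{-L(K_j^c)-J(A,K_j^c)}\Big]\\&-\nu(\Psi)\,E\Big[U\,\frac{Z_{K_j}}{Z_{K_0}}\,e^{-L(K_0\setminus K_j)-J(A,K_0\setminus K_j)}\Big].\end{aligned}$$
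The second term has the same form as the first, with $\Psi$ replaced by $\nu(\Psi)$ and $v$ restricted to $K_0\times K_0$. Note that
$$T_j(M_{K_j}U,K_j)=\nu(\Psi U)-\nu(\Psi)\nu_{K_0}(U).\tag{4.1}$$

Conditioning on $\mathcal A_{K_j}$ gives $T_j(U,\emptyset)=E[U\psi_j]$, where $\psi_j$ is bounded, even, $K_j$-local and $\mathcal G_{K_j}$-measurable. Define
$$\|U\|_{(j)}=\inf\Big\{\|E_{K_{j+1}}b\|_{q_{j+1}}:\ b\text{ is }K_{j+1}\text{-local},\ |U|\le bM_{S_j^-}M_{S_j^+}\Big\},$$
$$u_j=\|\psi_j\|_{m_j},\qquad B_j=\sup\big\{|T_j(U,A)-T_j(U,\emptyset)|:\ \|U\|_{(j)}\le1,\ A\subset K_j\big\}.$$
Integrating out the inner noise of $K_{j+1}$ and $S_j^\pm$, and using Hölder's inequality, gives
$$|T_j(U,A)|\le C(u_j+B_j)\|U\|_{(j)}.\tag{4.2}$$
Cutting $[-1,2]$ at the endpoints of $K_0$ and using Corollary 11 gives $u_0\le C$.

**Step 2: a bound for $B_j$.** We claim that
$$B_j\le C\ell_0^\kappa(\ell_j/\ell_0)^{1-\zeta}+C\sum_{i=0}^{j-2}\ell_i^\kappa(\ell_j/\ell_i)^{1-\zeta}(u_i+B_i).\tag{4.3}$$
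In particular, every $B_j$ is finite.

Let $|U|\le bM_{S_j^-}M_{S_j^+}$ with $\|E_{K_{j+1}}b\|_{q_{j+1}}\le2$. Put $O=K^c_{\min(j,1)}$. In both terms of $T_j$, insert the telescoping identity
$$1-e^{-J(A,K_j^c)}=\big(1-e^{-J(A,O)}\big)+\sum_{i=1}^{j-1}\big(1-e^{-J(A,S_i)}\big)e^{-J(A,K_i^c)}.$$

Bound the first summand by $J(K_j,O)=\int_{K_j}\int_Ov_{s't'}\,dt'\,ds'$, and treat the two terms of $T_j$ separately. Cut at $t'$ and at the endpoints of $K_j$. Integrate out the inner noise of the three pieces outside $K_j$. This leaves a product of three factors $F$, which is bounded in $L^{2m_*}$ by Corollary 11. Lemma 12, with exponents $(q_{j+1},m_j,n_j)$, gives the first term of (4.3).

The $i$-th summand contributes exactly $T_{i-1}\big(U_i,\,A\cup(K_{i-1}\setminus K_j)\big)$, where
$$U_i=U\,\frac{Z_{K_j}}{Z_{K_{i-1}}}\,e^{-L(K_{i-1}\setminus K_j)-J(A,S_{i-1})}\big(1-e^{-J(A,S_i)}\big).$$
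Let $V^\pm$ be the components of $K_i\setminus K_j$. Cutting gives $|U_i|\le b_iM_{S_{i-1}^-}M_{S_{i-1}^+}$, with the $K_i$-local variable
$$b_i=C\,b\,M_{S_j^-}M_{S_j^+}M_{V^-}M_{V^+}\,J(K_j,S_i).$$

To bound $\|E_{K_i}b_i\|_{q_i}$, test against a $\mathcal G_{K_i}$-measurable $\chi\ge0$ with $\|\chi\|_{m_i}\le1$. For each $t'\in S_i$, cut $V^\pm$ at $t'$ and integrate out the inner noise of the three pieces. This replaces $\chi M_{V^-}M_{V^+}$ by a $\mathcal G_{K_j}$-measurable variable $\Theta_{t'}$. By Hölder's inequality with exponents $m_i$ and $n_i$,
$$\|\Theta_{t'}\|_{m_j}\le\|\Theta_{t'}\|_{m_{i+1}}\le C .$$
Lemma 12 gives $\|U_i\|_{(i-1)}\le C\ell_i^\kappa(\ell_j/\ell_i)^{1-\zeta}$. Together with (4.2), this proves (4.3).

**Step 3: a bound for $u_j$.** Let $j\ge1$, and let $h$ be bounded and $K_j$-local with $\|h\|_{q_j}\le1$. By definition,
$$E[h\psi_j]=T_{j-1}(U,S_{j-1}),\qquad U=h\,\frac{Z_{K_j}}{Z_{K_{j-1}}}\,e^{-L(S_{j-1})},$$
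and $\|U\|_{(j-1)}\le C$. By (3.5),
$$E[h\psi_j]=E[h(1+\omega)\psi_{j-1}]+O(B_{j-1}),\qquad\|\omega\|_{n_{j-1}}\le C\ell_{j-1}^\beta .$$
Put $e_0=\psi_0$ and $e_j=\psi_j-E[\psi_{j-1}|\mathcal A_{K_j}]$. By duality,
$$\|e_j\|_{m_j}\le C(\ell_{j-1}^\beta u_{j-1}+B_{j-1}).\tag{4.4}$$

We have $\psi_j=\sum_{i\le j}E[e_i|\mathcal A_{K_j}]$. Each $e_i$ is even and $\mathcal G_{K_i}$-measurable, and $m_j\le m_i$. So Lemma 6 gives
$$\|\psi_j-E\psi_j\|_{m_j}\le C\sum_{i\le j}(\ell_j/\ell_i)^{2-2H}\|e_i\|_{m_i}.\tag{4.5}$$

To control the mean, note that $\|M_{K_j}\|_{(j)}\le C$. By (4.1) with $U=1$,
$$0=T_j(M_{K_j},K_j)=E\psi_j+E[f_{K_j}\psi_j]+O(B_j).$$
Hence
$$|E\psi_j|\le C(\ell_j^\beta u_j+B_j).\tag{4.6}$$

**Step 4: closing the estimates.** Fix $k$. Let $u^*$ and $B^*$ be the maxima over $j\le k$ of $8^{j\alpha}u_j$ and $8^{j\alpha}B_j$. Since $\alpha<\min(1-\zeta,2-2H)$, the bounds (4.3)–(4.6) give
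$$B^*\le C\ell_0^\kappa(1+u^*+B^*),\qquad u^*\le C(u_0+\ell_0^\beta u^*+B^*),$$
uniformly in $k$. We now fix $r_1$ so small that these imply $u^*+B^*\le C(u_0+\ell_0^\kappa)$.

Suppose $\ell_0\ge8r$, and choose $j$ with $r\le\ell_{j+1}<8r$. Cut $K_{j+1}$ at $x$ and apply Lemma 9 with $\varphi$ in place of $v_{st}$. This gives
$$\|M_{K_j}\varphi\|_{(j)}\le C\|E_{K_{j+1}}[M_{K_{j+1}}\varphi]\|_2\le Cr^{-a}.$$
By (4.1) and (4.2),
$$|\nu(\Psi\varphi)-\nu(\Psi)\nu_{K_0}(\varphi)|\le C(u_0+\ell_0^\kappa)\,r^{-a}(r/\ell_0)^\alpha .\tag{4.7}$$

**Step 5: conclusion.** For (i), take $\ell_0=\min(r_1,\Delta)\ge r_1\Delta$. If $\ell_0\ge8r$, apply (4.7) to $(\Psi-\nu(\Psi))/2$. Otherwise use $\nu(\varphi)\le Cr^{-a}$, which follows from Lemma 9 after cutting $[-1,2]$ at $x$.

For (ii), let $K^{(i)}$ have centre $x$ and half-length $8^i\ell$, for $0\le i\le n$, where $n$ is maximal with $8^n\ell\le r_1$. For $i<n$, apply (4.7) with $\Psi=1$, $K_0=K^{(i)}$, and $v$ restricted to $K^{(i+1)}\times K^{(i+1)}$. Then (3.5) gives $u_0\le C(8^i\ell)^\beta$, so
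$$|\nu_{K^{(i+1)}}(\varphi)-\nu_{K^{(i)}}(\varphi)|\le Cr^{\alpha-a}(8^i\ell)^{\beta-\alpha}.$$
The same bound with $i=n$ holds for $|\nu(\varphi)-\nu_{K^{(n)}}(\varphi)|$, because $u_0\le C$ and $8^n\ell>r_1/8$. Sum the geometric series. ∎

## 5. Proof of Theorem 1

The hypotheses say that $dH<\min(2,3-2H)$. So we may choose $a\ge dH$ as in Section 3, and then $\alpha$ with
$$a-1<\alpha<\min(1,2-2H).$$
Let $\nu^n$ be the measure given by the kernel $g\rho_n(x)1_{t-s>\delta_n}$. For $\delta>\delta_n$, let $\nu^{n,\delta}$ be given by $g\rho_n(x)1_{t-s>\delta}$.

Let $\Psi$ be a Borel function of $(X_{t_1},\dots,X_{t_k})$ with $|\Psi|\le1$, and put $t_0=0$. All the measures are symmetric under $X\mapsto-X$, so we may assume that $\Psi$ is even.

Interpolate linearly between the two kernels. This gives admissible kernels, with measures $\nu^{(\theta)}$, $0\le\theta\le1$, and
$$\frac d{d\theta}\nu^{(\theta)}(\Psi)=-g\iint_{\delta_n<t-s\le\delta}\operatorname{Cov}_{\nu^{(\theta)}}\big(\Psi,\rho_n(X_{st})\big)\,ds\,dt .$$
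By Proposition 13(i),
$$|\nu^n(\Psi)-\nu^{n,\delta}(\Psi)|\le C\int_0^\delta r^{\alpha-a}dr\int_0^1\sum_{i=0}^k|x-t_i|^{-\alpha}dx\le C(k+1)\delta^{\alpha+1-a}.\tag{5.1}$$

Fix $\delta$ and cover $[0,1]$ by cells of length at most $\delta$. Pairs with $t-s>\delta$ lie in different cells. By Lemma 8, $\nu^{n,\delta}$ converges in total variation as $n\to\infty$, to a limit that does not depend on the sequence $(\rho_n)$. By (5.1), the marginals of $\nu^n$ are Cauchy in total variation, and their limits do not depend on $(\rho_n,\delta_n)$.

Finally, cut $[0,1]$ at $t_1,\dots,t_k$. For every function $\Psi\ge0$ of $(X_{t_1},\dots,X_{t_k})$ and every $q>1$, Corollary 11 gives
$$\nu^n(\Psi)\le C_k\,E\Big[\Psi\prod_iF_{I_i}\Big]\le C_{k,q}\|\Psi\|_q .$$
This gives the density bounds and the moment bounds, uniformly in $n$. Kolmogorov's criterion gives tightness, and weak convergence follows. ∎

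## 6. Proof of Theorem 2

### Part (a)

Here $H<3/4$. Choose $a\in(\max(1,dH),3/2)$ and $\beta\in(1/2,\kappa)$.

Let $\mathcal D_n$ be the dyadic subintervals of $[0,1]$ of length $2^{-n}$. Write $L_\varepsilon=\sum_{n\ge0}L_{\varepsilon,n}$, where $L_{\varepsilon,n}$ contains the pairs $(s,t)$ lying in opposite halves of some $I\in\mathcal D_n$. Put $\theta_n=c\,2^{n(a-dH)}$, with $c$ chosen so that $\sum\theta_n^{-1}=1$. The kernel of $g\theta_nL_{\varepsilon,n}$ vanishes for $t-s>2^{-n}$. It is therefore admissible with $g_0$ independent of $n$ and $\varepsilon$.

Consider this kernel. For any dyadic $I$ with halves $I^\pm$, Proposition 10 and Corollary 11 give
$$Z_I\le Z_{I^-}Z_{I^+}\big(1+E[f_{I^-}f_{I^+}]\big)\le Z_{I^-}Z_{I^+}(1+C|I|^{2\beta}).$$
Since $2\beta>1$, it follows that $Z\le C\prod_{I\in\mathcal D_n}Z_I$. For $I\in\mathcal D_n$, the inequality $e^{-y}\le1-y+y^2/2$ for $y\geq 0$ and Lemma 8 give
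$$Z_I\le\exp\big(-EL(I)+C2^{-2n\kappa}\big).$$
As $2\kappa>1$, we conclude that
$$E\exp\big(-g\theta_n(L_{\varepsilon,n}-EL_{\varepsilon,n})\big)\le C .$$

Convexity of the exponential, with weights $\theta_n^{-1}$, now gives $\sup_\varepsilon Ee^{-g(L_\varepsilon-EL_\varepsilon)}<\infty$. This holds for every $g$, so these exponentials are uniformly integrable. By [HN, Theorem 1] they converge in probability to $e^{-g\bar L}$, and hence in $L^1$. ∎

### Part (b)

Take $a=dH\geq 3/2$ and $\alpha$ as in Section 5. Then $\kappa\le a-1<\alpha$. Write $\xi_{st}=X_{st}/(t-s)^H$.

**Lemma 14.** Consider admissible kernels $v=gp_\varepsilon+w$ with $0\le w(s,t,\cdot)\le(t-s)^{-a}$. There are $u,u',c_0>0$ such that the following holds for all $0\le s<t\le1$ with $r=t-s$ small, uniformly in $\varepsilon$ and $w$.

Let $K$ have centre $(s+t)/2$ and half-length $\ell=r^{1-u}$. Let $L'$ be the part of $L(K)$ that comes from pairs at distance greater than $\delta=r^{1+u'}$. Then $\|L'\|_2\le Cr^{3\kappa/4}$, and for every even $\varphi=\varphi(\xi_{st})$ with $|\varphi|\le1$,
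$$\nu(\varphi)=E\varphi-\operatorname{Cov}(\varphi,L')+O(r^{\kappa+c_0}).$$

*Proof.* We may assume $\varphi\ge0$, so that Proposition 13 applies to $r^{-a}\varphi$. Put $u'=u/(\alpha+1-a)$. Cover $K$ by cells of length at most $\delta$. By Lemma 8 and the bound on $w$,
$$\|L'\|_2\le C(\ell/\delta)^2\delta^\kappa\le Cr^{3\kappa/4},$$
once $u$ is fixed small enough. Now choose $\beta$ so close to $\kappa$ that $\beta+u(\alpha-\beta)>\kappa$. Proposition 13(ii) gives
$$|\nu(\varphi)-\nu_K(\varphi)|\le Cr^{\beta+u(\alpha-\beta)}.$$

Next remove from $L(K)$ the pairs at distance at most $\delta$. As in (5.1), with $\Psi=\varphi$, this changes the expectation by at most
$$C\delta^{\alpha+1-a}\ell^{1-\alpha}=Cr^{\kappa+u\alpha}.$$
Finally, since $L'\ge0$,
$$\frac{E[\varphi e^{-L'}]}{Ee^{-L'}}=E\varphi-\operatorname{Cov}(\varphi,L')+O(\|L'\|_2^2).\qquad∎$$

We also need an explicit Gaussian formula. If $\xi,\xi'$ are standard Gaussian vectors with cross-covariance $\varrho\,\mathrm{Id}$, then $E[p_b(\xi)p_{b'}(\xi')]=(2\pi)^{-d}((1+b)(1+b')-\varrho^2)^{-d/2}$. Therefore
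$$\operatorname{Cov}(p_b(\xi),p_{b'}(\xi'))=\sum_{m\ge1}c_m\big((1+b)(1+b')\big)^{-d/2-m}\varrho^{2m},\qquad c_m>0.\tag{6.1}$$
For $b=1$ and $0<b'\le1$, this lies between $c\varrho^2$ and $C\varrho^2$. Also, with $r'=t'-s'$, we have $p_\varepsilon(X_{s't'})=r'^{-a}p_{b'}(\xi_{s't'})$, where $b'=\varepsilon/r'^{2H}$.

*Singularity.* Let $g>g'\ge0$. Let $\mathcal R$ be the set of pairs $0<s<t<1$ with $r_-<t-s<r_+$, and put
$$T=\iint_{\mathcal R}(t-s)^{-a}p_1(\xi_{st})\,ds\,dt .$$
This is a bounded continuous function of the path. For $0\le\theta\le1$, define probability measures $\nu^+_\theta\propto e^{\theta T}\nu_{g,\varepsilon}$ and $\nu^-_\theta\propto e^{-\theta T}\nu_{g',\varepsilon}$. They come from the kernels
$$v^+_{st}=gp_\varepsilon(X_{st})+\theta1_{\mathcal R}(t-s)^{-a}\big(1-p_1(\xi_{st})\big),$$
$$v^-_{st}=g'p_\varepsilon(X_{st})+\theta1_{\mathcal R}(t-s)^{-a}p_1(\xi_{st}).$$
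Lemma 14 applies to both.

Let $(s,t)\in\mathcal R$ and $\varphi=p_1(\xi_{st})$, and take $\varepsilon\le r_-^{2H(1+u')}$. Let $\varrho$ be the correlation of $\xi_{st}$ and $\xi_{s't'}$. By (6.1), there is $\theta_0\in(0,1]$, depending only on $g-g'$ and $d$, such that
$$\operatorname{Cov}(\varphi,v^+_{s't'}-v^-_{s't'})\ge c\,r'^{-a}\varrho^2\qquad(\theta\le\theta_0,\ r'>\delta).$$
For a small constant $c_1$, we have $\varrho\ge1/2$ when $s'\in[s,s+c_1r]$ and $t'\in[t-c_1r,t]$. So Lemma 14 gives
$$\nu^+_\theta(\varphi)-\nu^-_\theta(\varphi)\le-cr^\kappa,$$
once $r_+$ is fixed small enough. Hence
$$\log\nu_{g,\varepsilon}(e^{\theta_0T})+\log\nu_{g',\varepsilon}(e^{-\theta_0T})=\int_0^{\theta_0}\big(\nu_\theta^+(T)-\nu_\theta^-(T)\big)d\theta\le-c\int_{r_-}^{r_+}r^{2-2dH}dr .$$

Let $\varepsilon\to0$. By Cauchy–Schwarz, the Hellinger affinity satisfies
$$\Big(\int\sqrt{d\nu_g\,d\nu_{g'}}\Big)^2\le\nu_g(e^{\theta_0T})\,\nu_{g'}(e^{-\theta_0T})\le\exp\Big(-c\int_{r_-}^{r_+}r^{2-2dH}dr\Big).$$
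Since $dH\ge3/2$, the right side tends to $0$ as $r_-\to0$. Thus $\nu_g\perp\nu_{g'}$.

*Non-Gaussianity.* Suppose $\nu_g$ is Gaussian for some $g>0$. By orthogonal invariance, $\xi_{0r}$ has law $N(0,\sigma_r^2\mathrm{Id})$ under $\nu_g$. So $\nu_g(p_b(\xi_{0r}))=(2\pi(b+\sigma_r^2))^{-d/2}$. Lemma 14 with $\varphi=p_1$ and $\varepsilon\to0$ gives $\sigma_r^2=1+O(r^{3\kappa/4})$.

Now take $\varphi=p_1-(3/2)^{d/2+1}p_2$. Its mean under $N(0,\sigma^2\mathrm{Id})$ has zero derivative at $\sigma^2=1$. Hence $\nu_g(\varphi)-E\varphi=O(r^{3\kappa/2})$.

On the other hand, for this $\varphi$ the factor $(1+b)^{-d/2-m}$ in (6.1) becomes $2^{-d/2-m}(1-(2/3)^{m-1})$. This is zero for $m=1$ and positive for $m\ge2$. As above, Lemma 14 gives $\nu_g(\varphi)-E\varphi\le-cr^\kappa$. For small $r$ this is a contradiction. ∎

## 7. Proof of Theorem 3

We show that a long straight stretch lowers the energy more cheaply than any confined path can. Put
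$$b=\sqrt\varepsilon,\qquad A=b^{-(d-1)/3},\qquad\tau=b/A,\qquad\chi=\tau^H/b=b^{H(d+2)/3-1}.$$
Then $A\to\infty$, $\tau\to0$ and $\tau b^{-d}=A^2$. Also $\chi=1$ if $H=3/(d+2)$, and $\chi\to0$ otherwise.

Let $\mathcal H$ be the Cameron–Martin space of $P$. By the spectral representation of fBm, it contains all smooth paths starting at $0$, and it embeds continuously in the $L^2$ Sobolev space of order $H+1/2>1$. So it embeds compactly in $W^{1,1}$. By Ehrling's lemma, for every $\eta>0$,
$$\|h'\|_{L^1}\le\eta\|h\|_{\mathcal H}+C_\eta\|h\|_\infty .\tag{7.1}$$

**Lower bound on the partition function.** Let $e$ be a unit vector and $y>0$, and put
$$m_\chi(y)=\int_0^\infty p_{1+\chi^2u^{2H}}(yue)\,du .$$
Shift $X$ by $h_t=yAte$. The substitution $t-s=\tau u$ gives $EL_\varepsilon(X+h)\le A^2m_\chi(y)$. By the Cameron–Martin formula and Jensen's inequality,
$$\log Ee^{-gL_\varepsilon}\ge-A^2\big(c_*y^2+gm_\chi(y)\big),\tag{7.2}$$
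where $c_*$ depends only on $H$.

We claim that there are $y,\Lambda>0$ and $0<k_1<k_2$ such that, for all small $\varepsilon$,
$$c_*y^2+gm_\chi(y)\le k_1,\qquad g\int_0^\Lambda p_{1+\chi^2u^{2H}}(0)\,du\ge k_2.\tag{7.3}$$

If $\chi\to0$, take $y=1$. Then $m_\chi(1)\le C\int_0^\infty\min(1,u^{-d})\,du$, and it suffices to take $\Lambda$ large.

If $\chi=1$, then $m_1(0)<\infty$ because $dH>1$. By Fatou's lemma and $H(d+2)=3$,
$$\liminf_{y\to0}\frac{m_1(0)-m_1(y)}{y^2}\ge c\int_0^\infty\frac{u^2\,du}{(1+u^{2H})^{d/2+1}}=\infty .$$
So $c_*y^2+gm_1(y)<gm_1(0)$ for some $y$. Taking $\Lambda$ large proves (7.3).

**Upper bound for confined paths.** Put
$$S(X)=gA^{-2}\iint_{0<s<t<1,\ t-s\le\Lambda\tau}p_\varepsilon(X_{st})\,ds\,dt .$$
Then $0\le S\le g\Lambda$ and $gL_\varepsilon\ge A^2S$. By (7.3), $\liminf_{\varepsilon\to0} ES\ge k_2$. Fix $k_1<k_3<k_4<k_2$. For $R_0$ large and $\varepsilon$ small, the set
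$$\mathcal E=\{S\ge k_4,\ \|X\|_\infty\le R_0\}$$
has probability bounded below by a positive constant.

Let $\mathcal B$ be the unit ball of $\mathcal H$. Borell's inequality [Bor] states that $P(\mathcal E+\lambda\mathcal B)\ge\mathsf N(\mathsf N^{-1}(P(\mathcal E))+\lambda)$, where $\mathsf N$ is the standard normal distribution function. So, for a large constant $k_5$,
$$P(X\notin\mathcal E+k_5A\mathcal B)\le e^{-k_3A^2}.$$

Suppose $\|X\|_\infty\le R$ and $X=Y+h$, with $Y\in\mathcal E$ and $\|h\|_{\mathcal H}\le k_5A$. Then $\|h\|_\infty\le R+R_0$, so (7.1) gives $\|h'\|_{L^1}=o(A)$ uniformly. Since $|\nabla p_\varepsilon|\le Cb^{-d-1}$,
$$|S(X)-S(Y)|\le CA^{-2}b^{-d-1}(\Lambda\tau)^2\|h'\|_{L^1}=C\Lambda^2\,\frac{\|h'\|_{L^1}}A\longrightarrow0 .$$
Thus $S(X)\ge k_3$ for small $\varepsilon$. It follows that
$$E\big[e^{-gL_\varepsilon};\ \|X\|_\infty\le R\big]\le2e^{-k_3A^2}.$$
With (7.2) and (7.3), this gives
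$$\nu_{g,\varepsilon}(\|X\|_\infty\le R)\le2e^{-(k_3-k_1)A^2}\longrightarrow0 .\qquad∎$$
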